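\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[Collapsing six-manifolds]{Collapsing simply connected six-manifolds with bounded Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed four-manifold of unit volume, the Euler characteristic and the signature can prevent the Ricci tensor from being small. This is the mechanism behind the Hitchin-Thorpe inequality. For simply connected manifolds of higher dimension, Petean showed that the scalar curvature can always be made small. It is natural to ask whether the same is true for the full Ricci tensor.

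In this paper, we answer this question in dimension six. We show that every closed simply connected six-manifold carries metrics of unit volume whose Ricci tensors tend to zero uniformly, along with all their covariant derivatives. To construct them, we cover the manifold by four open sets with commuting circle actions, shrink the orbits, and insert Taub-NUT metrics along the surfaces of fixed points.
\end{abstract}
\maketitle

\section{Introduction}

A closed manifold is said to collapse under a given curvature bound if it admits metrics of arbitrarily small volume which satisfy this bound. The standard way to produce such metrics is to shrink the orbits of locally defined torus actions (see e.g. \cite{Cheeger-Gromov}, \cite{Gromov1}, \cite{PP1}, \cite{PP2}). If only the Ricci curvature has to stay bounded, one may also glue in small copies of complete Ricci flat manifolds (see e.g. \cite{Anderson}, \cite{Foscolo}, \cite{Gross-Wilson}, \cite{LeBrun1}).

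We are interested in the following problem: does every closed simply connected manifold of dimension $n \geq 5$ collapse with a two-sided bound on the Ricci curvature? After rescaling, this amounts to finding metrics of unit volume which solve the equation $\Ric=0$ up to an arbitrarily small error. It is an approximate version of the question of whether there are topological obstructions to Einstein metrics above dimension four (cf. \cite{Besse}).

In dimension four, the answer is negative. The formulae which lead to the Hitchin-Thorpe inequality \cite{Hitchin} give
\[\int_M |\Ric_g|^2 \, d\vol_g \geq 8\pi^2 \, (3\,|\tau(M)|-2\,\chi(M))\]
for every metric $g$ on a closed oriented four-manifold $M$. For example, the connected sum of five copies of $\mathbb{CP}^2$ does not collapse with bounded Ricci curvature, although it admits a circle action. LeBrun \cite{LeBrun2} found further obstructions using the Seiberg-Witten equations. Our main result shows that there is no obstruction in the next even dimension:

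\begin{theorem}
\label{main.thm}
Let $M$ be a closed, simply connected, smooth manifold of dimension $6$. Then there is a family of smooth metrics $\hat{g}_t$ on $M$, defined for $t$ large, such that $\vol(M,\hat{g}_t) \to 0$ as $t \to \infty$ and
\[\sup_M |D^k \Ric_{\hat{g}_t}|_{\hat{g}_t} \leq C_k\]
for every integer $k \geq 0$. The constants $C_k$ do not depend on $t$.
\end{theorem}

Multiplying $\hat{g}_t$ by $\vol(M,\hat{g}_t)^{-\frac{1}{3}}$, we obtain the following consequence:

\begin{corollary}
\label{unit.volume}
Every closed simply connected six-manifold $M$ admits a sequence of metrics of unit volume along which $\sup_M |D^k \Ric| \to 0$ for every $k \geq 0$. In particular, $\inf_g \int_M |\Ric_g|^3 \, d\vol_g = 0$.
\end{corollary}

Thus, no topological lower bound for the scale-invariant norm of the Ricci tensor can obstruct Einstein metrics on a simply connected six-manifold. Moreover, an Einstein metric with non-zero scalar curvature on such a manifold never minimizes this norm. In contrast, K\"ahler-Einstein metrics of negative scalar curvature on complex surfaces do minimize it, by \cite{LeBrun2}.

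Let us compare Theorem \ref{main.thm} with earlier work. Petean \cite{Petean} proved that closed simply connected manifolds of dimension at least five have non-negative Yamabe invariant, so they collapse with bounded scalar curvature. Paternain and Petean \cite{PP1} showed that closed simply connected five-manifolds collapse with a lower bound on the sectional curvature, and with a two-sided bound in the spin case. The analogous problems in higher dimensions are discussed in \cite{PP2}. In dimension six, the Chern-Gauss-Bonnet theorem rules out a two-sided bound on the sectional curvature unless $\chi(M)=0$. In our construction, the curvature concentrates along a closed surface $Z \subset M$. Near $Z$, the metric $\hat{g}_t$ is the product of a metric on $Z$ and a Taub-NUT metric. Everywhere else, it has uniformly bounded curvature.

The proof has three steps. First, we obtain $M$ by surgery on a link of three-spheres in a manifold with a circle action. This is in the spirit of Wall's description of torsion-free spin six-manifolds by links in $S^6$ (cf. \cite{Wall}), and relies on a theorem of Kreck \cite{Kreck}. Second, we change the circle action near the link so that the surgery becomes equivariant. Here we use rotations of the normal directions, as in the connected sum constructions of \cite{Gromov1} and \cite{PP1}. The main difficulty is that the link need not embed in the orbit space. However, an h-principle due to Gromov \cite{Gromov2} allows us to immerse it (see also \cite{Eliashberg-Mishachev}, \cite{Rourke-Sanderson}), and along a double curve the rotations about the two sheets can be made to commute. Third, we shrink the orbits by the method of Cheeger and Gromov \cite{Cheeger-Gromov} and insert Taub-NUT metrics at the fixed points. The Taub-NUT metric plays the same role in the collapse of K3 surfaces (cf. \cite{Foscolo}, \cite{Gross-Wilson}).

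The first step is specific to dimension six, and we do not settle the problem in higher dimensions. We also do not obtain a uniform bound on the diameter.

\section{The Taub-NUT metric and its truncation}
\label{taub.nut}

In this section, we recall the Taub-NUT metric and cut it off at a fixed distance from the origin. Let $S^1$ act on $\mathbb{C}^2$ by scalar multiplication. We write $r=|x|^2$ for $x \in \mathbb{C}^2$. Together with the Hopf map, this identifies $(\mathbb{C}^2 \setminus \{0\})/S^1$ with $(0,\infty) \times S^2$. Let $g_{S^2}$ be the round metric of radius $1$, and let $\eta$ be the standard connection form of the Hopf fibration, normalized to have integral $2\pi$ over each orbit. For $\ell>0$, the Taub-NUT metric is
\[g_{\mathrm{tn},\ell} = \Big ( 1+\frac{\ell}{2r} \Big ) \, (dr^2+r^2 \, g_{S^2}) + \ell^2 \, \Big ( 1+\frac{\ell}{2r} \Big )^{-1} \, \eta^2.\]
It extends to a smooth Ricci flat metric on $\mathbb{C}^2$ (cf. \cite{Hawking}).

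Fix a smooth function $\chi: \mathbb{R} \to [0,1]$ with $\chi=1$ on $(-\infty,\frac{1}{4}]$ and $\chi=0$ on $[\frac{1}{2},\infty)$. We define a smooth metric on $\mathbb{C}^2$ by
\[\bar{g}_\ell = f_\ell \, (dr^2+r^2 \, g_{S^2}) + \ell^2 \, f_\ell^{-1} \, \eta^2, \qquad f_\ell = 1+\chi(r) \, \frac{\ell}{2r}.\]

\begin{proposition}
\label{truncation}
For $0<\ell \leq 1$, the metric $\bar{g}_\ell$ has the following properties:
\begin{itemize}
\item[(i)] It is Ricci flat for $r \leq \frac{1}{4}$.
\item[(ii)] It agrees with $dr^2+r^2 \, g_{S^2}+\ell^2 \, \eta^2$ for $r \geq \frac{1}{2}$.
\item[(iii)] We have $|D^k \Rm| \leq C_k$ for $\frac{1}{4} \leq r \leq 1$.
\item[(iv)] The set $\{r \leq 1\}$ has volume at most $C\ell$.
\end{itemize}
The constants do not depend on $\ell$.
\end{proposition}

\begin{proof}
Statements (i) and (ii) hold by definition. In a local trivialization of the Hopf fibration, we have $\eta = d\theta+A$, where $A$ is a one-form on an open subset of $S^2$. In terms of the coordinate $\Theta = \ell\theta$, the metric is
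\[f_\ell \, (dr^2+r^2 \, g_{S^2}) + f_\ell^{-1} \, (d\Theta+\ell A)^2.\]
For $\frac{1}{4} \leq r \leq 1$, this expression is independent of $\Theta$, and is a smooth family of metrics for $\ell$ in the closed interval $[0,1]$. This proves (iii). Finally, the volume of $\{r \leq 1\}$ equals $8\pi^2 \ell \int_0^1 f_\ell \, r^2 \, dr$, which gives (iv).
\end{proof}

\section{A surgery description of simply connected six-manifolds}

We first describe the circle actions from which the construction starts.

\begin{definition}
A smooth circle action on a closed six-manifold is \emph{admissible} if it is free outside a non-empty closed surface $F$, and $F$ has an invariant tubular neighborhood $F \times \mathbb{C}^2$ on which the circle acts by scalar multiplication on $\mathbb{C}^2$.
\end{definition}

Surfaces are allowed to be disconnected. Scalar multiplication on the complex coordinates defines admissible actions on
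\[S^6 \subset \mathbb{R}^3 \times \mathbb{C}^2 \qquad \text{and} \qquad S^3 \times S^3 \subset (\mathbb{R}^2 \times \mathbb{C}) \times (\mathbb{R}^2 \times \mathbb{C}).\]
The fixed surfaces are a sphere and a torus, respectively. If two manifolds carry admissible actions, we may form their equivariant connected sum at fixed points, using a gluing map which matches the trivializations of the normal bundles. The resulting action is again admissible. We need one more example.

\begin{lemma}
\label{non.spin.model}
There is a closed simply connected six-manifold $X_1$ with an admissible circle action such that $H_2(X_1;\mathbb{Z}) = \mathbb{Z}_2$ and $w_2(X_1) \neq 0$.
\end{lemma}

\begin{proof}
The Wu manifold $SU(3)/SO(3)$ is a simply connected five-manifold with $H_2 = \mathbb{Z}_2$ and $w_2 \neq 0$. Let $Y$ be the complement of an open ball in it. The complement of an open invariant tubular neighborhood of a free orbit in $S^6$ is diffeomorphic to $S^4 \times D^2$. Its boundary is equivariantly diffeomorphic to $\partial Y \times S^1$, where the circle acts on the second factor. Gluing gives a manifold
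\[X_1 = (Y \times S^1) \cup (S^4 \times D^2)\]
with an admissible action.

Up to homotopy, $X_1$ is obtained from $Y \times S^1$ by attaching a two-cell along a generator of $\pi_1(Y \times S^1) = \mathbb{Z}$, followed by a six-cell. Hence $X_1$ is simply connected, and $H_2(X_1;\mathbb{Z}) = H_2(Y \times S^1;\mathbb{Z}) = \mathbb{Z}_2$. Since $Y \times S^1$ is not spin, neither is $X_1$.
\end{proof}

We will use the following special case of Kreck's stable classification theorem.

\begin{theorem}[M.~Kreck \cite{Kreck}]
\label{kreck}
Let $B$ be either $BSpin$ or $BSO$. Let $X$ and $X'$ be closed six-manifolds with the same Euler characteristic, whose stable normal bundles lift to $3$-connected maps $X \to B$ and $X' \to B$. If $X$ and $X'$ are bordant over $B$, then $X \# m(S^3 \times S^3)$ and $X' \# m(S^3 \times S^3)$ are diffeomorphic for some $m \geq 0$.
\end{theorem}

The bordism hypothesis is automatically satisfied, since $\Omega_6^{Spin} = \Omega_6^{SO} = 0$. By a \emph{framed link} in a six-manifold $X$ we mean an embedding $L \times \mathbb{R}^3 \to X$, where $L$ is a finite disjoint union of copies of $S^3$. Surgery on the link replaces each copy of $S^3 \times D^3$ by $D^4 \times S^2$.

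\begin{proposition}
\label{surgery.description}
Every closed simply connected six-manifold $M$ is obtained by surgery on a framed link in a closed six-manifold $X$ which carries an admissible circle action.
\end{proposition}

\begin{proof}
Choose finitely many generators for the kernel of $w_2: \pi_2(M) \to \mathbb{Z}_2$. By general position, they are represented by disjoint embedded two-spheres. An oriented bundle of rank $4$ over $S^2$ is determined by $w_2$, so these spheres have trivial normal bundles. Let $X'$ be the result of surgery on them.

Up to homotopy, the trace of the surgeries is obtained from $M$ by attaching three-cells, and from $X'$ by attaching four-cells. Therefore, $X'$ is simply connected and $\pi_2(X') = \pi_2(M)/\ker w_2$. This identification respects $w_2$, since the classes $w_2(M)$ and $w_2(X')$ are restrictions of the corresponding class of the trace.

If $M$ is spin, then $X'$ is $2$-connected. In this case, we put $B=BSpin$ and $X_0=S^6$. If $M$ is not spin, then $w_2: \pi_2(X') \to \mathbb{Z}_2$ is an isomorphism. In this case, we put $B=BSO$ and take $X_0$ to be the manifold in Lemma \ref{non.spin.model}. In both cases, the normal maps $X' \to B$ and $X_0 \to B$ induce isomorphisms on $\pi_1$ and $\pi_2$. As $\pi_3(B)=0$, they are $3$-connected.

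The Euler characteristics of $X'$ and $X_0$ are even, so we can make them equal by taking connected sums with copies of $S^3 \times S^3$. By Theorem \ref{kreck}, there are integers $m,m' \geq 0$ such that
\[X := X' \# m(S^3 \times S^3) \cong X_0 \# m'(S^3 \times S^3).\]
The manifold on the right carries an admissible circle action.

A connected sum with $S^3 \times S^3$ is the result of surgery on a trivially framed two-sphere in a small ball. Hence $X$ is obtained from $M$ by surgery on a collection of disjoint framed two-spheres. Reversing these surgeries, we recover $M$ by surgery on a framed link in $X$.
\end{proof}

\section{Modifying the circle action near the link}

In general, the circle action on $X$ does not survive the surgery. In this section, we replace it by several circle actions defined on open subsets. The following notion is a special type of T-structure in the sense of \cite{Cheeger-Gromov} and \cite{Gromov1}.

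\begin{definition}
\label{system}
Let $M$ be a closed six-manifold, and let $Z \subset M$ be a closed surface. A \emph{circle system} on $M$ with fixed surface $Z$ consists of smooth functions $\rho_1,\ldots,\rho_N \geq 0$ such that the sets $U_i = \{\rho_i>0\}$ cover $M$, together with a smooth circle action on each $U_i$. The generators $V_i$ of these actions are required to satisfy the following conditions:
\begin{itemize}
\item[(i)] We have $V_i(\rho_j)=0$ on $U_i$ and $[V_i,V_j]=0$ on $U_i \cap U_j$.
\item[(ii)] For each $x \in M \setminus Z$, the vectors $V_i(x)$ with $x \in U_i$ are linearly independent.
\item[(iii)] Each component $Z_0$ of $Z$ has a tubular neighborhood $Z_0 \times \mathbb{C}^2$ on which one function $\rho_i$ equals $1$, the others vanish, and $V_i$ generates scalar multiplication on $\mathbb{C}^2$.
\end{itemize}
\end{definition}

For the rest of this section, we fix an admissible action on $X$ with fixed surface $F$, and a framed link in $X$. Since $3+2<6$, we may assume that the link is disjoint from $F$. Let $V$ be the generator of the action, and let $\pi: X \setminus F \to Q$ be the projection to the orbit space. This is a principal circle bundle over a five-manifold.

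We need the h-principle for directed embeddings, in the form given in Section 2.2 of \cite{Eliashberg-Mishachev}.

\begin{theorem}[M.~Gromov \cite{Gromov2}; see also \cite{Eliashberg-Mishachev}, \cite{Rourke-Sanderson}]
\label{directed}
Let $P$ be a manifold of dimension $p$ without closed components, let $W$ be a manifold of dimension greater than $p$, and let $\mathcal{A}$ be an open subset of the Grassmann bundle of tangent $p$-planes of $W$. Suppose that the tangential lift of an embedding $\iota: P \to W$ is homotopic, through maps covering $\iota$, to a map into $\mathcal{A}$. Then $\iota$ is isotopic to an embedding whose tangent planes all lie in $\mathcal{A}$.
\end{theorem}

We write $\mathbb{R}^3 = \mathbb{C} \times \mathbb{R}$, and denote by $\iota: L \times \mathbb{C} \to X \setminus F$ the restriction of the framed link to $L \times \mathbb{C}$. We identify $L$ with $L \times \{0\}$. The germ of $\iota$ along $L$ determines the framing up to homotopy and up to the sign of the third vector on each component. A reflection of $S^2$ extends over $D^4 \times S^2$, so these signs do not affect the result of the surgery. We may therefore change the germ of $\iota$ by an isotopy.

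\begin{lemma}
\label{transverse}
After an isotopy, we may assume that $\iota$ is transverse to $V$ near $L$, and that $\pi \circ \iota|_L$ is a self-transverse immersion without triple points.
\end{lemma}

\begin{proof}
Fix an auxiliary metric on $X$. The unit normal of $\iota$ and the field $V/|V|$ are sections of an $S^5$-bundle over $L \times \mathbb{C}$. The base has the homotopy type of a three-dimensional complex, so the two sections are homotopic. Their orthogonal complements give a homotopy from the tangential lift of $\iota$ to a field of hyperplanes transverse to $V$. By Theorem \ref{directed}, we may assume that $\iota$ is transverse to $V$. Then $\pi \circ \iota$ is a local diffeomorphism.

A generic immersion of a three-manifold in a five-manifold is self-transverse and has no triple points. A small perturbation of $\pi \circ \iota|_L$ lifts to a small perturbation of $\iota|_L$, which extends to a $C^1$-small ambient isotopy. This preserves transversality to $V$ near $L$.
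\end{proof}

Let $\Gamma \subset L$ denote the preimage of the set of double points of $\pi \circ \iota|_L$. It is a closed one-manifold, possibly empty, with a free involution $s \mapsto \bar{s}$ which exchanges the two preimages of each double point. We put $B_R = \{z \in \mathbb{C}: |z|<R\}$, and view $S^1$ as the unit circle in $\mathbb{C}$.

\begin{lemma}
\label{normal.form}
After a further isotopy, the map
\[\Psi: E := L \times B_4 \times S^1 \to X \setminus F, \qquad \Psi(x,z,\zeta) = \zeta \cdot \iota(x,z),\]
is a local diffeomorphism with the following property. There are a tubular neighborhood $\Gamma \times B_4$ of $\Gamma$ in $L$, with coordinates $(s,w)$, and a smooth function $\kappa: \Gamma \to S^1 \setminus \{1\}$, such that two distinct points of $E$ have the same image if and only if they are of the form
\begin{equation}
\label{partners}
(s,w,z,\zeta) \qquad \text{and} \qquad (\bar{s},z,w,\kappa(s) \, \zeta).
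\end{equation}
\end{lemma}

\begin{proof}
The map $\psi = \pi \circ \iota$ is a local diffeomorphism near $L$. Hence the involution of $\Gamma$ extends uniquely to an involution $\sigma$ of a neighborhood of $\Gamma$ in $L \times \mathbb{C}$ satisfying $\psi \circ \sigma = \psi$. Let $z$ be the projection to $\mathbb{C}$, and put $w = z \circ \sigma$. By self-transversality, $(w,z)$ is a submersion near $\Gamma$ with zero set $\Gamma$. A tubular retraction onto $\psi(\Gamma)$ in $Q$ lifts to a retraction $s$ onto $\Gamma$ which commutes with $\sigma$. The map $(s,w,z)$ identifies a neighborhood of $\Gamma$ with a neighborhood of $\Gamma \times \{0\}$ in $\Gamma \times \mathbb{C}^2$, and
\[\sigma(s,w,z) = (\bar{s},z,w).\]
Choose a smooth retraction $R$ of a neighborhood of $L$ onto $L$ which agrees with $(s,w,z) \mapsto (s,w,0)$ near $\Gamma$. Then $(R,z)$ is a diffeomorphism near $L$ which induces the identity on $L$ and on its normal bundle. Its germ is therefore isotopic to the identity. After reparametrizing by this map, we may assume that $(s,w)$ are coordinates on the factor $L$.

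We next normalize the relative position of the two sheets along the orbits. Near $\Gamma$, define an $S^1$-valued function $K$ by $\iota(p) = K(p) \cdot \iota(\sigma(p))$. Then $K \circ \sigma = K^{-1}$. Moreover, $K$ omits the value $1$, since $\iota$ is injective. Let $\kappa = K|_\Gamma$. Near $\Gamma$, we can write $K(s,w,z) = \kappa(s) \, e^{i\gamma(s,w,z)}$, where $\gamma$ is real-valued, vanishes on $\Gamma$, and satisfies $\gamma \circ \sigma = -\gamma$. After multiplying $\gamma$ by a cutoff function which equals $1$ near $\Gamma$, we put
\[\iota_\lambda = e^{-i\lambda\gamma/2} \cdot \iota, \qquad 0 \leq \lambda \leq 1.\]
Each $\iota_\lambda$ covers $\psi$ and agrees with $\iota$ on $\Gamma$. It is therefore an immersion which is injective on $L$, and hence an embedding near $L$. Near $\Gamma$, we have $\iota_1(p) = \kappa(s) \cdot \iota_1(\sigma(p))$. We replace $\iota$ by $\iota_1$.

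Finally, let $\varepsilon>0$ be small. Since $L$ is compact and $\psi$ is locally injective, two distinct points of $L \times B_\varepsilon$ have the same image under $\psi$ if and only if they lie in $\Gamma \times B_\varepsilon \times B_\varepsilon$ and are exchanged by $\sigma$. Rescaling $z$ and $w$ by the factor $4/\varepsilon$ completes the proof.
\end{proof}

\begin{proposition}
\label{existence.of.system}
Let $M$ be obtained by surgery on a framed link in a closed six-manifold $X$ with an admissible circle action. Then $M$ carries a circle system.
\end{proposition}

\begin{proof}
We first construct a circle system on $X$ which is adapted to the link, and then perform the surgery.

\textit{Step 1: Cutoff functions.} Since $\Gamma$ is compact and $\kappa$ omits the value $1$, there is an open arc $J \subset S^1$ such that $J \cap \kappa(s) J = \emptyset$ for all $s \in \Gamma$. By Lemma \ref{normal.form}, $\Psi$ is an embedding on $L \times B_4 \times J$. Choose smooth functions $a,b,c: E \to [0,1]$ as follows:
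\begin{itemize}
\item The function $a$ depends only on $|z|$, has compact support in $\{1<|z|<3\}$, and equals $1$ on $\{\frac{3}{2} \leq |z| \leq \frac{5}{2}\}$.
\item The functions $b$ and $c$ depend only on $(|z|,\zeta)$, and have compact support in $\{\frac{3}{2}<|z|<\frac{5}{2}, \, \zeta \in J\}$.
\item We have $b=1$ on the support of $c$, and $c=1$ on a non-empty open set.
\end{itemize}
Moreover, let $\beta: \mathbb{R} \to [0,1]$ be a smooth even function which vanishes exactly at $0$ and equals $1$ outside $(-1,1)$.

A point of $X$ has at most two preimages under $\Psi$. We denote the values of $a,b,c$ at these preimages by $a_\nu,b_\nu,c_\nu$ for $\nu \in \{1,2\}$, and assign the value $0$ if a preimage is missing. Note that $b_1 b_2=0$ by the choice of $J$. We define
\begin{align*}
\rho_1 &= (1-a_1) \, (1-a_2), \\
\rho_2 &= \beta(a_1+b_1-a_2-b_2) \, (1-c_1) \, (1-c_2), \\
\rho_3 &= a_1 \, a_2 \, (1-b_1) \, (1-b_2), \\
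\rho_4 &= c_1+c_2.
\end{align*}
These expressions are symmetric in the two preimages. Since $\Psi$ is a local diffeomorphism and $a,b,c$ have compact support, they define smooth functions on $X$.

We claim that the sets $U_i=\{\rho_i>0\}$ cover $X$. Suppose that $\rho_1=\rho_2=\rho_4=0$ at some point. After relabeling, we have $a_1=1$ and $a_2+b_2=a_1+b_1 \geq 1$. If $a_2<1$, then $b_2=0$, which is impossible. Hence $a_2=1$ and $b_1=b_2$. As $b_1b_2=0$, both numbers vanish, and so $\rho_3=1$.

\textit{Step 2: The circle actions.} Let $\Phi$ be the vector field on $E$ which generates the rotation of $z$. Let $H$ be the vector field on $E$ which generates the Hopf action on each component $S^3$ of $L$. We denote by $\Phi_\nu$ and $H_\nu$ their local push-forwards from the $\nu$-th preimage. At a point with two preimages, we use the coordinates $(s,w,z,\zeta)$ of the first. By (\ref{partners}), the fields $V$, $\Phi_1$, and $\Phi_2$ then generate the rotations of $\zeta$, $z$, and $w$, respectively. In particular, they commute. Moreover, all the functions $a_\nu,b_\nu,c_\nu$ depend only on $(s,|w|,|z|,\zeta)$, so they are invariant under both $\Phi_1$ and $\Phi_2$.

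We define
\begin{align*}
V_1 &= V && \text{on $U_1$,} \\
V_2 &= \Phi_\nu && \text{on $U_2$, where $\nu$ is chosen so that $a_\nu+b_\nu$ is largest,} \\
V_3 &= \Phi_1+\Phi_2 && \text{on $U_3$,} \\
V_4 &= H_\nu && \text{on $U_4$, where $\nu$ is chosen so that $c_\nu>0$.}
\end{align*}
Each of these fields generates a smooth circle action. Indeed, $U_1$ is invariant under the original action. On $U_2$, the two numbers $a_\nu+b_\nu$ are different, and the chosen preimage identifies $U_2$ with an open subset of $E$ which is invariant under the flow of $\Phi$. Similarly, $U_4$ is identified with the set $\{c>0\}$, which is invariant under the flow of $H$. Finally, every point of $U_3$ has two preimages, and the simultaneous rotation of $w$ and $z$ is compatible with the identification (\ref{partners}).

\textit{Step 3: Compatibility.} The fields $V_2$ and $V_3$ preserve all the functions $\rho_j$ by Step 2. On $U_1$, we have $a_\nu<1$, hence $b_\nu=c_\nu=0$, for both values of $\nu$. Since $a_1$ and $a_2$ are invariant under $V$, the field $V_1$ also preserves all the $\rho_j$. The fields $V_1,V_2,V_3$ commute on the overlaps of their domains.

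These three fields are also linearly independent away from $F$, wherever they are defined. On $U_3$, we have $w \neq 0$ and $z \neq 0$, so $V$, $\Phi_\nu$, and $\Phi_1+\Phi_2$ are linearly independent for either value of $\nu$. On $U_2$, the chosen preimage satisfies $z \neq 0$, so $V$ and $V_2$ are linearly independent.

It remains to consider $U_4$. Label the preimages so that $c_1>0$. Then $a_1=b_1=1$ and $b_2=c_2=0$. This gives $a_1+b_1-a_2-b_2 \geq 1$. Therefore, on $U_4$ we have
\begin{equation}
\label{inner.region}
\rho_1=\rho_3=0, \qquad \rho_2=1-c_1, \qquad \rho_4=c_1.
\end{equation}
These functions are invariant under $V_4=H_1$. The only other field which is defined at a point of $U_4$ is $V_2=\Phi_1$. The fields $H_1$ and $\Phi_1$ commute and are linearly independent there.

Near $F$, we have $\rho_1=1$ and $\rho_2=\rho_3=\rho_4=0$. Thus we have constructed a circle system on $X$ with fixed surface $F$.

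\textit{Step 4: The surgery.} Choose a small closed ball $D^3 \subset B_4 \times J$ such that $c=1$ near $L \times D^3$. The restriction of $\Psi$ to $L \times B_4 \times J$ is, up to the action of an element of $S^1$, a tubular neighborhood of the link which extends $\iota$. Hence surgery on $\Psi(L \times D^3)$ produces $M$.

By (\ref{inner.region}), we have $\rho_4=1$ and $\rho_1=\rho_2=\rho_3=0$ near $\Psi(L \times D^3)$. We extend these functions by the same constants over each new piece $D^4 \times S^2$. The Hopf action on $S^3 \times S^2$ extends over $D^4 \times S^2$ as scalar multiplication on $D^4 \subset \mathbb{C}^2$. This gives a circle system on $M$. Its fixed surface is the union of $F$ and the spheres $\{0\} \times S^2$.
\end{proof}

\section{Uniform curvature estimates away from the fixed surface}

Throughout this section, we consider a circle system on a closed six-manifold $M$ with fixed surface $Z$. The construction below is that of Cheeger and Gromov \cite{Cheeger-Gromov}. We give the details, since we need the exact form of the metrics near $Z$.

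We may assume that the tubular neighborhoods in Definition \ref{system} are disjoint. On their union $Z \times \mathbb{C}^2$, we use the function $r$ and the form $\eta$ from Section \ref{taub.nut}. Fix a metric $g_Z$ on $Z$, and a number $\delta \in (0,\frac{1}{4}]$ such that $\max_i \rho_i \geq 4\delta$ at each point of $M$.

\begin{lemma}
\label{invariant.metric}
There is a metric $g$ on $M \setminus Z$ which is invariant under $V_i$ on the set $\{\rho_i>2\delta\}$ for each $i$, and satisfies
\[g = g_Z+dr^2+r^2 \, g_{S^2}+\eta^2\]
for $0<r \leq 2$.
\end{lemma}

\begin{proof}
Let $g_0$ be any metric on $M \setminus Z$ which has the required form for $0<r \leq 2$. For each non-empty set $I \subset \{1,\ldots,N\}$, the circle actions with indices in $I$ define a torus action on $\bigcap_{i \in I} U_i \setminus Z$. Let $g_I$ be the average of $g_0$ under this action. Choose a smooth function $\varphi: \mathbb{R} \to [0,1]$ with $\varphi=0$ on $(-\infty,\delta]$ and $\varphi=1$ on $[2\delta,\infty)$, and put
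\[\varphi_I = \prod_{i \in I} \varphi(\rho_i) \, \prod_{j \notin I} (1-\varphi(\rho_j)).\]
Since $\max_i \rho_i \geq 4\delta$, the functions $\varphi_I$ with $I \neq \emptyset$ form a partition of unity. The support of $\varphi_I$ is contained in $\bigcap_{i \in I} U_i$. We define $g = \sum_I \varphi_I \, g_I$.

On the set $\{\rho_i>2\delta\}$, only the terms with $i \in I$ contribute, and each of them is invariant under $V_i$. For $0<r \leq 2$, there is only one term, and $g_0$ is already invariant under the corresponding circle action. Hence $g=g_0$ there.
\end{proof}

Let $h: \mathbb{R} \to [0,\infty)$ be a smooth function with $h(s)=0$ for $s \leq 0$ and $h(s)=e^{2s}$ for $s \geq 1$. We put $u_i = \rho_i-3\delta$. For $t \geq \delta^{-1}$, we define a metric $g_t$ on $M \setminus Z$ by prescribing its inverse:
\[g_t^{-1} = t^{-2} \, \Big ( g^{-1} + \sum_{i=1}^N h(tu_i) \, V_i \otimes V_i \Big ).\]
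The $i$-th summand is supported in $\{\rho_i \geq 3\delta\}$, so $g_t$ is smooth. For $0<r \leq 2$, we have
\begin{equation}
\label{metric.near.Z}
g_t = t^2 \, (g_Z+dr^2+r^2 \, g_{S^2}+\ell(t)^2 \, \eta^2),
\end{equation}
where $\ell(t) = (1+e^{2(1-3\delta)t})^{-\frac{1}{2}} \leq e^{-\delta t}$.

\begin{proposition}
\label{outer.estimates}
Let $\Omega = M \setminus \{r<1\}$. Then $\sup_\Omega |D^k \Rm_{g_t}|_{g_t} \leq C_k$ for each $k \geq 0$, and $\vol(\Omega,g_t) \leq C \, t^6 \, e^{-\delta t}$. The constants do not depend on $t$.
\end{proposition}

\begin{proof}
Since $\Omega$ is compact, it suffices to prove both estimates in a fixed neighborhood of a given point $x \in \Omega$. Let $I = \{i: \rho_i(x)>2\delta\}$. On a neighborhood of $x$, we have $\rho_i>2\delta$ for $i \in I$ and $u_j<0$ for $j \notin I$. The fields $V_i$ with $i \in I$ commute and are linearly independent. Hence there are local coordinates $(y,\theta) \in \mathbb{R}^{6-|I|} \times \mathbb{R}^I$ in which $V_i = \frac{\partial}{\partial \theta_i}$. The functions $u_i$ and the matrix $G$ of $g^{-1}$ depend only on $y$. After shrinking the chart, we may assume that they are bounded in every $C^k$-norm, and that $G \geq C^{-1} \, \mathrm{Id}$. The matrix of $t^2 \, g_t^{-1}$ is
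\[G_t(y) = G(y) + \mathrm{diag} \big ( 0,(h(tu_i(y)))_{i \in I} \big ).\]
At each point, some $i \in I$ satisfies $u_i \geq \delta$. Consequently,
\[\det G_t \geq C^{-1} \prod_{i \in I} (1+h(tu_i)) \geq C^{-1} \, e^{2\delta t}.\]
The volume density of $g_t$ is $t^6 \, (\det G_t)^{-\frac{1}{2}}$, so the volume estimate follows.

To estimate the curvature at a point $(y_0,\theta_0)$, we put $\lambda_i = (1+h(tu_i(y_0)))^{\frac{1}{2}}$ and introduce the coordinates
\[\tilde{y} = t \, (y-y_0), \qquad \tilde{\theta}_i = t \, \lambda_i^{-1} \, \theta_i.\]
In these coordinates, $g_t^{-1}$ has the matrix
\[\tilde{G}(\tilde{y}) = \Lambda^{-1} \, G_t(y_0+t^{-1} \tilde{y}) \, \Lambda^{-1}, \qquad \Lambda = \mathrm{diag} \big ( \mathrm{Id},(\lambda_i)_{i \in I} \big ).\]
Since $C^{-1} \Lambda^2 \leq G_t(y_0) \leq C \Lambda^2$, we have $C^{-1} \, \mathrm{Id} \leq \tilde{G}(0) \leq C \, \mathrm{Id}$. All derivatives of positive order of the function $\tilde{y} \mapsto tu_i(y_0+t^{-1}\tilde{y})$ are bounded independently of $t$. Moreover, $|h^{(m)}| \leq C_m \, (1+h)$ for each $m$. Hence the derivatives of order $m$ of $\tilde{y} \mapsto h(tu_i(y_0+t^{-1}\tilde{y}))$ at $\tilde{y}=0$ are bounded by $C_m \, \lambda_i^2$. Since $\lambda_i \geq 1$, it follows that each derivative of $\tilde{G}$ at $\tilde{y}=0$ is bounded independently of $t$ and $y_0$. This gives the estimates for the curvature tensor and its covariant derivatives.
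\end{proof}

\section{Inserting Taub-NUT metrics along the fixed surface}

We now modify $g_t$ near $Z$ so that it extends smoothly to $M$.

\begin{proposition}
\label{collapse}
Suppose that a closed six-manifold $M$ carries a circle system. Then there are smooth metrics $\hat{g}_t$ on $M$, defined for $t$ large, and constants $\delta,C,C_k>0$ such that $\vol(M,\hat{g}_t) \leq C \, t^6 \, e^{-\delta t}$ and $\sup_M |D^k \Ric_{\hat{g}_t}|_{\hat{g}_t} \leq C_k$ for each $k \geq 0$.
\end{proposition}

\begin{proof}
With the notation of the previous section, we define
\[\hat{g}_t = \begin{cases} g_t & \text{on $\Omega$,} \\ t^2 \, (g_Z+\bar{g}_{\ell(t)}) & \text{on $Z \times \{r \leq 1\}$.} \end{cases}\]
By Proposition \ref{truncation}(ii) and (\ref{metric.near.Z}), the two formulae agree for $\frac{1}{2} \leq r \leq 2$. Hence $\hat{g}_t$ is a smooth metric on $M$.

On $\Omega$, the required estimates follow from Proposition \ref{outer.estimates}. On $Z \times \{r \leq 1\}$, the metric is a Riemannian product. The Ricci tensor of $g_Z$ does not depend on $t$. By parts (i) and (iii) of Proposition \ref{truncation}, the Ricci tensor of $\bar{g}_{\ell(t)}$ and its covariant derivatives are uniformly bounded on $\{r \leq 1\}$. Multiplying the metric by $t^2 \geq 1$ does not increase these norms. Finally, part (iv) shows that $Z \times \{r \leq 1\}$ has volume at most $C \, t^6 \, \ell(t) \leq C \, t^6 \, e^{-\delta t}$.
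\end{proof}

\textit{Proof of Theorem \ref{main.thm}.}
Proposition \ref{surgery.description} presents $M$ as the result of surgery on a framed link in a manifold with an admissible circle action. Proposition \ref{existence.of.system} then provides a circle system on $M$, and the metrics in Proposition \ref{collapse} have the stated properties. \qed

\end{document}
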